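\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\begin{document}

\title{A Removal Lemma for Systems of Polynomial Equations over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a removal lemma for nonlinear equations. Let $V$ be a geometrically irreducible variety of bounded degree in the variables $x_1,\ldots,x_m$, over a prime field or a finite field $\F_q$ of large characteristic, and assume that $V$ has Cauchy--Schwarz complexity one. If $V$ has $o(q^{\dim V})$ points with $x_i\in X_i$, then deleting $o(q)$ elements from each $X_i$ leaves no smooth such point. The hypothesis holds for every absolutely irreducible equation in at least three variables, and for systems of $c$ equations in general position in at least $2c+1$ variables. The variables may also range over varieties of any dimension. As consequences we obtain a Roth theorem for polynomial equations and a removal lemma for word equations in linear algebraic groups. The proof combines the hypergraph Removal Lemma with an inverse theorem, with polynomial bounds, which shows that such systems are controlled by Artin representations of bounded complexity.
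\end{abstract}

\section{Introduction}

Green~\cite{green} showed that if a linear equation has few solutions in given subsets of an abelian group, then a few deletions destroy them all. Kr\'al', Serra and Vena~\cite{ksv09} extended this to the equation $x_1\cdots x_m=1$ in any finite group. They~\cite{ksv12} and Shapira~\cite{shapira} then proved Green's conjecture for systems of linear equations over finite fields. Later work~\cite{szegedy,ksv13,vena} treats systems over abelian groups. All these proofs depend on a group law, either through Fourier analysis or through a representation of the system by a hypergraph.

Nonlinear equations in dense subsets of finite fields have been studied one family at a time. Gyarmati and S\'ark\"ozy~\cite{gs} considered equations such as $a+b=cd$. Three-term polynomial and rational progressions were treated by Bourgain and Chang~\cite{bc}, Peluse~\cite{peluse}, Dong, Li and Sawin~\cite{dls}, and Hong and Lim~\cite{hl}, and generalized Fermat equations by Chow, Lim and Mudgal~\cite{clm}. The work closest to ours is that of Tao~\cite{tao15}, who showed that a polynomial $P(x,y)$ expands unless it has an additive or multiplicative form. Here we prove a removal lemma for general polynomial systems of complexity one, whatever groups they conceal.

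A \emph{system of size at most $D$} consists of at most $D$ equations over $\F_q$, of degree at most $D$, in at most $D$ scalar variables. These variables are grouped into vector variables $x_1,\ldots,x_m$, and some may be left over as auxiliary variables. We always assume that the reduced variety $V$ of solutions is geometrically irreducible, and that no $x_i$ is constant on it. Let $W_i$ be the Zariski closure of $x_i(V)$, and put $d=\dim V$ and $d_i=\dim W_i$. For $I\subset[1,m]$, let $\dim x_I$ be the dimension of the projection of $V$ to the variables indexed by $I$.

The system has \emph{complexity one at $i$} if $[1,m]\setminus\{i\}$ can be partitioned into two sets $I$ and $J$ such that
$$\dim x_{I\cup\{i\}}=\dim x_I+d_i\qquad\mbox{and}\qquad \dim x_{J\cup\{i\}}=\dim x_J+d_i .$$
It has \emph{complexity one} if this holds at every $i$. For linear systems this is the condition of Green and Tao~\cite{gt}. Our main theorem reads as follows.

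\begin{theorem}[Removal Lemma for polynomial systems]\label{th:main}
For every $\eps>0$ and $D$ there is $\delta>0$ with the following property. Let $q$ be a prime, or a power of a prime $p\ge 1/\delta$. Let $V$ be given by a system over $\F_q$ of size at most $D$ and complexity one, and let $X_i\subset W_i(\F_q)$.

If at most $\delta q^d$ points of $V(\F_q)$ satisfy $x_i\in X_i$ for all $i$, then there are sets $X_i'\subset X_i$ with $|X_i\setminus X_i'|\le\eps q^{d_i}$ such that no smooth point of $V(\F_q)$ satisfies $x_i\in X'_i$ for all $i$.
\end{theorem}

Suppose that the $x_i$ are scalars, that $V\subset\mathbb A^m$ has codimension $c$, and that every $m-c$ coordinates are algebraically independent on $V$. Then $V$ has complexity one as soon as $m\ge 2c+1$. In particular, the theorem applies to every absolutely irreducible equation which involves $m\ge3$ variables.

Singular points have to be excluded. Let $p\equiv3\pmod 4$, and let each $X_i$ be the set of nonzero squares of $\F_p$. The absolutely irreducible equation
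$$x_1(x_2-x_3)^2+x_2(x_1-x_3)^2=0$$
then has only the $(p-1)/2$ solutions $x_1=x_2=x_3$. They are singular points, and $o(p)$ deletions cannot destroy them.

We give two applications. The first extends Roth's theorem to polynomial equations. The example above shows that its hypothesis on the gradient cannot be dropped.

\begin{corollary}\label{cor:roth}
Let $P\in\F_p[x_1,\ldots,x_m]$ be absolutely irreducible, of degree at most $D$, and involve all its $m\ge3$ variables. Suppose that $P(x,\ldots,x)$ is the zero polynomial and $(\nabla P)(x,\ldots,x)$ is not identically zero. Then every $X\subset\F_p$ with $|X|\ge\alpha p$ contains at least $\delta p^{m-1}$ solutions of $P=0$, where $\delta=\delta(\alpha,m,D)>0$.
\end{corollary}

The second concerns non-abelian groups. In contrast with~\cite{ksv09}, each variable may occur many times in the equation.

\begin{corollary}\label{cor:word}
Fix a word $w$ in $m-1\ge2$ letters in which every letter has nonzero exponent sum. Let $G\subset GL_n$ be a connected algebraic group over $\F_p$, where $n$ and the degrees of the equations of $G$ are bounded. If $w(x_1,\ldots,x_{m-1})=x_m$ has $o(|G(\F_p)|^{m-1})$ solutions with $x_i\in X_i\subset G(\F_p)$, then they can all be destroyed by deleting $o(|G(\F_p)|)$ elements from each $X_i$.
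\end{corollary}

The main step is an inverse theorem, Theorem~\ref{th:inverse} below. For complexity one systems, it shows that Artin representations play the role which additive characters play for linear equations. Its proof builds on two ideas from~\cite{tao15}: the algebraic regularity lemma, and the use of the group configuration theorem after the Cauchy--Schwarz inequality. The group configuration theorem also underlies the Elekes--Szab\'o theorem and its extensions~\cite{es,bb,cps}, which concern sets in characteristic zero.

Theorem~\ref{th:main} does not contain the theorem of~\cite{ksv12,shapira}. It says nothing about systems of higher complexity, such as four-term progressions, or about large fields of small characteristic. We leave both cases open for nonlinear systems.

We use the hypergraph Removal Lemma of Gowers~\cite{gowers} and of Nagle, R\"odl, Schacht and Skokan~\cite{nrs,rs}, in the partite form given by Tao~\cite{tao06}.

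\begin{theorem}\label{th:hyper}
For every $m$ and $\eps>0$ there is $\delta>0$ with the following property. Let $N_1,\ldots,N_m$ be nonempty finite sets and let $E_i\subset\prod_{j\ne i}N_j$. Call $(n_1,\ldots,n_m)$ a simplex if $(n_j)_{j\ne i}\in E_i$ for all $i$. If there are at most $\delta\prod_j|N_j|$ simplices, then they can all be destroyed by deleting at most $\eps\prod_{j\neq i}|N_j|$ elements from each $E_i$.
\end{theorem}

\section{Main result and its proof}\label{sec:main}

This section derives Theorem~\ref{th:main} from the inverse theorem, which is proved in Section~\ref{sec:inverse}. The characteristic of $\F_q$ is denoted by $p$. A variety or a map has \emph{bounded size} if it is described by a bounded number of polynomials of bounded degree in a bounded number of variables. We use the Lang--Weil estimate~\cite{lw} without further comment.

\subsection{Outline of the proof}

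By the inverse theorem, each $X_i$ can be replaced by a function of the Frobenius class of $x_i$ in a Galois cover of an open subset of $W_i$. We pull these covers back to $V$ and obtain a finite group $M$. The Frobenius classes of the points of $V$ equidistribute in a coset $\cC\subset M$, and the condition imposed on $x_i$ is invariant under a normal subgroup $N_i$. This is a problem about a group, so it has a hypergraph representation even though $V$ has none.

Counting only gives information about typical points of $V$. However, the Frobenius class of \emph{every} smooth point at which the covers are unramified lies in $\cC$. This is what allows us to destroy all the smooth solutions.

\subsection{Trace functions}

Assume that $p$ is odd and identify $\overline{\mathbb Q}_2$ with $\mathbb C$. Sawin~\cite{sawin} attaches a \emph{complexity} to each constructible sheaf on affine space. A sheaf on a subvariety is extended by zero. We need the following properties, in which all varieties and maps have bounded size and no bound depends on $q$.

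\begin{itemize}
\item[(C1)] The complexity bounds the sum of the compactly supported Betti numbers, and it does not increase on passing to a direct summand.
\item[(C2)] Bounded complexity is preserved by direct sums, tensor products, duals, restrictions, pullbacks and direct images with compact support.
\item[(C3)] A lisse sheaf on a smooth curve has bounded complexity if its rank and its Swan conductors are bounded.
\end{itemize}

Let $U\subset W_i$ be a nonempty smooth open set, defined by the nonvanishing of a polynomial of degree at most $C$. Let $\rho$ be a unitary representation of $\pi_1(U)$ with finite image, whose dimension and complexity are at most $C$. The function $t$ equal to $\tr\rho(\mathrm{Frob}_x)$ for $x\in U(\F_q)$, and to $0$ elsewhere, is called a \emph{$C$-trace function}. For functions $f_i\colon W_i(\F_q)\to\mathbb C$ put
$$\|f_i\|_C=\sup_t\big|\E_{x\in W_i(\F_q)}f_i(x)\overline{t(x)}\big|,\qquad
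\Lambda(f_1,\ldots,f_m)=q^{-d}\sum_{v\in V(\F_q)}\prod_{i=1}^mf_i(x_i(v)),$$
where $t$ runs over the $C$-trace functions.

\begin{theorem}[Inverse theorem]\label{th:inverse}
For every $D$ there is $C$ with the following property. If $p\ge C$, the system has size at most $D$ and complexity one at $i$, and $|f_j|\le1$ for all $j$, then
$$|\Lambda(f_1,\ldots,f_m)|\le C\big(\|f_i\|_C+1/p\big)^{1/C}.$$
\end{theorem}

\subsection{Removal in a coset}

The next lemma adapts the hypergraph representations of~\cite{ksv12,szegedy}.

\begin{lemma}\label{lem:coset}
For every $m$ and $\eps>0$ there is $\delta>0$ with the following property. Let $N_1,\ldots,N_m$ and $M_0$ be normal subgroups of a finite group, with $N_i\subset M_0$, and let $\cC$ be a coset of $M_0$. Let $A_i\subset\cC$ be a union of cosets of $N_i$, and suppose that $|\bigcap A_i|\le\delta|\cC|$. Then $\bigcap A_i\subset\bigcup B_i$, where each $B_i\subset\cC$ is a union of cosets of $N_i$ and $|B_i|\le\eps|\cC|$.
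\end{lemma}

\begin{proof}
Let $\delta'$ be given by Theorem~\ref{th:hyper} for $\eps/2m$, and put $\delta=\eps\delta'/2$ and $N=N_1\cdots N_m$. The cosets of $N$ in which $\bigcap A_i$ has density more than $\delta'$ cover at most $\eps|\cC|/2$ elements. Put them in $B_1$.

Let $h_0N\subset\cC$ be any other coset. Say that $(n_j)_{j\ne i}$, with $n_j\in N_j$, \emph{represents} the coset $h_0(\prod_{j\ne i}n_j)N_i$. Let $E_i$ consist of the tuples which represent a coset contained in $A_i$. By normality, $(n_1,\ldots,n_m)$ is a simplex if and only if $h_0n_1\cdots n_m\in\bigcap A_i$. A product of independent uniform elements $n_j\in N_j$ is uniform on $N$. Hence the simplices have density at most $\delta'$, and all cosets of $N_i$ in $h_0N$ have equally many representatives. Apply Theorem~\ref{th:hyper}, and put a coset of $N_i$ in $B_i$ if at least a fraction $1/m$ of its representatives were deleted. These cosets cover at most $\eps|N|/2$ elements of $h_0N$.

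Let $h\in h_0N\cap\bigcap A_i$, and choose $(n_1,\ldots,n_m)$ uniformly subject to $h_0n_1\cdots n_m=h$. Each representative of $hN_i$ extends to exactly one such tuple, so $(n_j)_{j\ne i}$ is a uniform representative of $hN_i$. The tuple is a simplex, so one of its $m$ faces was deleted. For some $i$ this happens with probability at least $1/m$, and then $h\in B_i$.
\end{proof}

\subsection{Reduction of the sets}

We begin the proof of Theorem~\ref{th:main}, with $5\eps$ in place of $\eps$ and with $\eps<1/2$. We may assume that $p$ is large in terms of $\eps$ and $D$. Indeed, for the remaining prime fields it suffices to make $\delta q^d<1$. For the rest of this section, ``bounded'' means bounded in terms of $\eps$ and $D$, and $o(1)$ refers to $p\to\infty$.

Let $\delta_1$ be given by Lemma~\ref{lem:coset} for $\eps_1=\eps/8m$, and put $\delta=\delta_1(\eps/2)^m/4$. Let $C$ be given by Theorem~\ref{th:inverse}, and choose $0<\eta\le\eps$ with $mC(3C\eta)^{1/C}\le\delta$. Fix a continuous function $\psi\colon[0,1]\to[0,1]$ equal to $1$ on $[0,\eps]$ and to $0$ on $[2\eps,1]$.

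We approximate the indicator function $f_i$ of $X_i$ by a weak regularity argument in the manner of~\cite{fk}. Start with $\tilde f_i=0$. A \emph{test} is one of the functions $\pm\mathrm{Re}\,t/C$, $\pm\mathrm{Im}\,t/C$ or $\pm\psi(\tilde f_i)$, where $t$ is a $C$-trace function. If $\E(f_i-\tilde f_i)\xi>\eta$ for some test $\xi$, replace $\tilde f_i$ by $\tilde f_i+\eta\xi$, truncated to $[0,1]$. This lowers $\E(f_i-\tilde f_i)^2$ by at least $\eta^2$, so the process stops after at most $\eta^{-2}$ steps. At the end,
$$\tilde f_i=\Phi_i(t_{i1},t_{i2},\ldots),$$
where the $t_{ij}$ are a bounded number of $C$-trace functions. Here $\Phi_i$ belongs to a finite list, depending only on $\eps$ and $D$, of continuous functions with values in $[0,1]$.

Since $\|f_i-\tilde f_i\|_C\le2C\eta$, applying Theorem~\ref{th:inverse} to each variable in turn gives
\begin{equation}\label{eq:few}
\Lambda(\tilde f_1,\ldots,\tilde f_m)\le2\delta .
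\end{equation}
Moreover $\E f_i\psi(\tilde f_i)\le\E\tilde f_i\psi(\tilde f_i)+\eta\le3\eps$, and so
\begin{equation}\label{eq:light}
|\{x\in X_i:\tilde f_i(x)\le\eps\}|\le(3\eps+o(1))q^{d_i}.
\end{equation}

\subsection{Construction of the group $M$}

Let $V^{\rm sm}$ be the smooth locus of $V$. Choose a dense open set $U_i\subset W_i$ of bounded size on which the representations defining the $t_{ij}$ are all defined, and over which $x_i\colon V^{\rm sm}\to W_i$ is smooth. For large $p$ this is possible by generic smoothness in characteristic zero and compactness. Let $V^\circ$ be the set of points of $V^{\rm sm}$ with $x_i\in U_i$ for all $i$.

Let $\rho_i$ be the pullback to $\pi_1(V^\circ)$ of the sum of the representations defining the $t_{ij}$, and put $\rho=\bigoplus_i\rho_i$. Let $M$ be the image of $\rho$, a finite group of unitary matrices of bounded dimension $n$. Let $M_0$ be the image of the geometric fundamental group, and let $N_i$ be the kernel of $\rho_i$ on $M_0$. Every $v\in V^\circ(\F_q)$ has a Frobenius element $h_v\in M$, defined up to conjugacy. As $V^\circ$ is geometrically connected, all the $h_v$ lie in one coset $\cC$ of $M_0$, and $\cC$ is invariant under conjugation.

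Put $\tau_\ell=(1\oplus\rho\oplus\bar\rho)^{\otimes\ell}$.

\begin{claim}\label{cl:equi}
If $R$ is an operator of norm at most $1$ which commutes with $\tau_\ell(M)$, then
$$q^{-d}\sum_{v\in V^\circ(\F_q)}\tr\big(R\,\tau_\ell(h_v)\big)=\E_{h\in\cC}\tr\big(R\,\tau_\ell(h)\big)+O_{\ell,\eps,D}(q^{-1/2}).$$
\end{claim}

\begin{proof}
The function $\tr(R\,\tau_\ell(\cdot))$ is a combination, with bounded coefficients, of the characters of the irreducible summands $\nu$ of $\tau_\ell$. Apply the Grothendieck--Lefschetz trace formula to $\nu$. The group $H^{2d}_c$ contributes $q^d$ times the trace of Frobenius on the $M_0$-coinvariants, which is $q^d\,\E_{h\in\cC}\tr\nu(h)$. On the other cohomology groups the eigenvalues have modulus at most $q^{d-1/2}$, by Deligne~\cite{deligne}. Their number is bounded by (C1) and (C2).
\end{proof}

Applying $\Phi_i$ to the traces of the summands of $\rho_i$ gives an $N_i$-invariant class function $\gamma_i\colon M\to[0,1]$ with $\gamma_i(h_v)=\tilde f_i(x_i(v))$. Approximate the $\Phi_i$ uniformly by polynomials in their arguments and the conjugates of these. Then Claim~\ref{cl:equi} and~(\ref{eq:few}) give $\E_{h\in\cC}\prod_i\gamma_i(h)\le2\delta+o(1)$. So the sets
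$$A_i=\{h\in\cC:\gamma_i(h)\ge\eps/2\}$$
satisfy $|\bigcap A_i|\le\delta_1|\cC|$. Let $B_i$ be the sets given by Lemma~\ref{lem:coset}, so that $|B_i|\le\eps_1|\cC|$.

The sets $B_i$ have no regularity, and we must smooth them before returning to $V$.

\begin{claim}\label{cl:smooth}
There are $N_i$-invariant functions $\beta_i\colon\cC\to[0,1]$, also invariant under conjugation, such that:
\begin{itemize}
\item[{\rm(a)}] $\sum_i\beta_i(h)\ge1/2$ whenever $\gamma_i(h)\ge\eps$ for all $i$;
\item[{\rm(b)}] $\sum_{v\in V^\circ(\F_q)}\beta_i(h_v)\le2\eps_1q^d$.
\end{itemize}
\end{claim}

\begin{proof}
By uniform continuity there is $\omega\in(0,1)$, depending only on $\eps$ and $D$, such that $\|u-1\|\le\omega$ implies $|\gamma_i(hu)-\gamma_i(h)|\le\eps/2$. Put
$$\kappa(u)=\tr\tau_{2\ell}(u)=(1+2\,\mathrm{Re}\tr u)^{2\ell},\qquad\kappa_0=\E_{u\in M_0}\kappa(u).$$
Then $\kappa_0\ge1$, since it is the dimension of a nonzero space of invariants. If $\|u-1\|>\omega$, then $\kappa(u)\le(2n+1-\omega^2)^{2\ell}$. By compactness of the unitary group and the pigeonhole principle, the proportion of $u\in M_0$ with $\|u-1\|\le\omega/\sqrt{2n}$ is bounded below. These satisfy $\kappa(u)\ge(2n+1-\omega^2/2)^{2\ell}$. Hence, for a suitable bounded $\ell$, at least half of the mass of $\kappa$ on $M_0$ lies within $\omega$ of the identity.

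Let $b_i$ be the average of the indicator function of $B_i$ under conjugation by $M$, and put
$$\beta_i(h)=\kappa_0^{-1}\,\E_{u\in M_0}\kappa(u)b_i(hu).$$
The invariance properties are clear. The set $\bigcap A_i$ is invariant under conjugation, so $\sum_ib_i\ge1$ on it. If $\gamma_i(h)\ge\eps$ for all $i$ and $\|u-1\|\le\omega$, then $hu\in\bigcap A_i$. This proves~(a).

For~(b), note that $\beta_i(h)=\kappa_0^{-1}\tr(R\,\tau_{2\ell}(h))$ with $R=\E_{h'\in\cC}\,b_i(h')\tau_{2\ell}(h')^{-1}$. This operator has norm at most $1$ and commutes with $\tau_{2\ell}(M)$. The mean of $\beta_i$ on $\cC$ is $|B_i|/|\cC|\le\eps_1$, so (b) follows from Claim~\ref{cl:equi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Delete from $X_i$:
\begin{itemize}
\item the points outside $U_i$;
\item the points where $\tilde f_i\le\eps$;
\item the points $x_i(v)$ with $v\in V^\circ(\F_q)$ and $\beta_i(h_v)\ge1/2m$.
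\end{itemize}
A surviving smooth solution $v$ would lie in $V^\circ$, with $\gamma_i(h_v)>\eps$ and $\beta_i(h_v)<1/2m$ for all $i$. This contradicts Claim~\ref{cl:smooth}(a).

There are $o(q^{d_i})$ points of the first kind, and~(\ref{eq:light}) bounds those of the second kind. Let $x_i(v)$ be of the third kind. The fibre of $x_i$ in $V^\circ$ through $v$ is smooth. Hence its geometric component $Y$ containing $v$ is defined over $\F_q$, and $|Y(\F_q)|\ge q^{d-d_i}/2$. Since $x_i$ is constant on $Y$, the geometric fundamental group of $Y$ maps into $N_i$. So $\beta_i(h_{v'})=\beta_i(h_v)$ for all $v'\in Y(\F_q)$. By Claim~\ref{cl:smooth}(b), there are at most $8m\eps_1q^{d_i}=\eps q^{d_i}$ points of the third kind. In total we have deleted at most $5\eps q^{d_i}$ points from $X_i$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:roth} and~\ref{cor:word}]
In Corollary~\ref{cor:roth}, at most $D$ of the solutions $(x,\ldots,x)$ with $x\in X$ are singular. For large $p$, deleting $\alpha p/2m$ elements from each of $m$ copies of $X$ cannot destroy all the others, and Theorem~\ref{th:main} gives the result. For bounded $p$ the diagonal solutions suffice.

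In Corollary~\ref{cor:word}, the variety of solutions is isomorphic to $G^{m-1}$, so it is smooth and geometrically irreducible. For large $p$, the hypothesis on $w$ makes its projection to any $m-1$ of the variables \'etale at the identity. Hence it has complexity one.
\end{proof}

\section{Proof of Theorem~\ref{th:inverse}}\label{sec:inverse}

We apply the Cauchy--Schwarz inequality until a certain dimension stops decreasing. At that point the variety is a finite cover of the equation $g_1+g_2+g_3+g_4=0$ in a commutative algebraic group. We then show that this cover comes from covers of the four separate variables, and we conclude by Fourier analysis.

\subsection{Passing to characteristic zero}

Suppose that the theorem fails for some $D$. For each $n$ take a counterexample with $C=n$, and fix a nonprincipal ultrafilter. We may assume that $i$, the partition at $i$ and the grouping of the variables do not depend on $n$. Write $f=f_i$, $W=W_i$ and $\theta=|\Lambda(f_1,\ldots,f_m)|$. Along the sequence,
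$$p\ge n,\qquad q^{-1/n}<\theta=O(1),\qquad\|f\|_n<(\theta/n)^n .$$
Call a quantity \emph{large} if its modulus is at least $c\,\theta^{1/c}$ for some fixed $c>0$ and almost all $n$. Errors of size $O(q^{-1/8})$ do not affect largeness. To reach a contradiction, it suffices to show that $\|f\|_C$ is large for some fixed $C$.

Let $K$ be the ultraproduct of the fields $\F_q$. It has characteristic zero. Its algebraic closure $k$ is the union of the ultraproducts $K_j$ of the fields $\F_{q^j}$, and the Frobenius maps induce an automorphism $\sigma$ of $k$ with fixed field $K$. Varieties over $K$ are ultraproducts of varieties of bounded size, and dimensions and geometric irreducibility are preserved. A \emph{function} will mean an ultraproduct of uniformly bounded complex functions. Sums over $K$-points are computed in the factors.

We work in an algebraically closed field $\Omega\supset k$ of infinite transcendence degree. A \emph{function field} is a finitely generated regular extension $E\subset\Omega$ of $K$. For a tuple $y$ in $E$ and a function $F$, put
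$$\E_EF(y)=q^{-\dim X}\sum_{v\in X(K)}F(y(v)),$$
where $X$ is a model of $E$ on which $y$ is regular. Changing the model changes this by $O(1/q)$.

We write $\acl(a)$ for the algebraic closure of $K(a)$, and $\dim a$ and $\dim(a/b)$ for the transcendence degrees of $a$ over $K$ and over $K(b)$. The notation $a\perp_cb$ means that $\dim(a/bc)=\dim(a/c)$. Put
$$\iota(a;b)=\dim a-\dim(a/b).$$
Call the pair $(a,b)$ \emph{modular} if $a$ and $b$ are independent over $\acl(a)\cap\acl(b)$. Equivalently, this intersection has transcendence degree $\iota(a;b)$. Recall that every irreducible variety over an algebraically closed field has a smallest field of definition.

\subsection{Auxiliary lemmas}

Let $b$ be a tuple in a function field $E$, and put $B=E\cap\acl(b)$. To \emph{copy $E$ over $b$} is to choose a $B$-embedding $e\mapsto e'$ of $E$ in $\Omega$ whose image $E'$ is independent of $E$ over $B$. The extension $E/B$ is regular. Hence $EE'$ is a function field, and the embedding extends by the identity on $\acl(b)$.

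\begin{lemma}\label{lem:copy}
If $\E_EF(a)F'(b)$ is large, then after copying over $b$ the average $\E_{EE'}F(a)\overline{F(a')}$ is large. Moreover $\iota(a;a')\le\iota(a;b)$, and equality implies that $(a,b)$ is modular.
\end{lemma}

\begin{proof}
Take models $X\to Y$ of $E$ and $B$, flat with geometrically irreducible fibres. Then $X\times_YX$ is a model of $EE'$, and the first assertion is the Cauchy--Schwarz inequality on $Y(K)$.

Next, $\dim(a'/a)\ge\dim(a'/ab)=\dim(a/b)$, which is the stated inequality. If equality holds, the locus of $a'$ over $\acl(ab)$ is defined over $\acl(a)$ as well as over $\acl(b)$, and hence over their intersection. This variety is also the locus of $a$ over $\acl(b)$. So $(a,b)$ is modular.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $z$ be an algebraically independent tuple in $E$, and let $\E_EF(y)$ be large. Then $y$ specializes to a tuple $y^*$ in a function field $E^*$ of transcendence degree $\dim(E/z)$, such that $\E_{E^*}F(y^*)$ is large and $\dim t^*=\dim(t/z)$ for every subtuple $t$ of $y$.
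\end{lemma}

\begin{proof}
Shrink a model $X$ of $E$ so that the map $z$ is smooth and every map $(z,t)$ has constant rank. Each fibre of $z$ has a bounded number of geometric components, and only those defined over $K$ have $K$-points. By the pigeonhole principle, the average over one of these components is large. Let $E^*$ be its function field.
\end{proof}

The next lemma is the usual specialization argument for algebraic closures; see~\cite{hrushovski}. Products of fields denote composita.

\begin{lemma}\label{lem:spec}
Let $J\subset L$ be algebraically closed subfields of $\Omega$ containing $k$, and let $t\perp_JL$. Let $B_0,B_1,B_2$ be subfields of $L$, where $B_1$ and $B_2$ are algebraically closed and contain $J$. Then
$$L\cap B_0\acl(B_1,t)\acl(B_2,t)\subset B_0B_1B_2 .$$
\end{lemma}

\begin{proof}
Let $e$ lie in the left side. Write $e$ as a rational function, over $B_0$, of roots of monic polynomials with coefficients in $B_1(t)$ or $B_2(t)$. The existence of such an expression is a constructible condition on $t$ with parameters in $L$. So it holds on a dense open subset of the locus of $t$ over $L$. This locus is defined over $J$, and its $J$-points are dense. Substitute one of them for $t$.
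\end{proof}

The following is a form of Tao's algebraic regularity lemma~\cite{tao15}.

\begin{lemma}\label{lem:reg}
Let $(a,b)$ be a modular pair, let $E$ be a function field finite over $K(a,b)$, and put $E_0=E\cap\acl(a)\acl(b)$. Then for all functions $F$ and $F'$,
$$\E_EF(a)F'(b)=\E_{E_0}F(a)F'(b)+O(q^{-1/8}).$$
\end{lemma}

\begin{proof}
Put $A=E\cap\acl(a)$, $B=E\cap\acl(b)$ and $J=A\cap B$. If $e\in\acl(a)\cap\acl(b)$, the coefficients of its minimal polynomial over $E$ lie in $J$. Hence $\acl(J)=\acl(a)\cap\acl(b)$, and $A\perp_JB$. Both $A$ and $B$ are regular over $J$. So $AB$ has a model $O$ which is open in a fibre product $X_A\times_{X_J}X_B$. We may assume that $E$ and $E_0$ have models $X$ and $X_0$ which are finite \'etale over $O$.

For $(\alpha,\beta)\in O(K)$, let $w(\alpha,\beta)$ be the number of $K$-points of $X$ above it, minus the number for $X_0$. Let $R$ be the geometrically irreducible variety of tuples $(\alpha,\alpha',\beta,\beta')$ over a common point of $X_J$ whose four mixed pairs lie in $O$. By two applications of the Cauchy--Schwarz inequality, it suffices to prove that
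$$\sum_{R(K)}w(\alpha,\beta)w(\alpha,\beta')w(\alpha',\beta)w(\alpha',\beta')=O(q^{\dim R-1/2}).$$
Expand the product. Each of the sixteen terms counts the $K$-points of a finite \'etale cover of $R$. Pair the terms which differ only in having $X$ or $X_0$ over $(\alpha,\beta)$. We show that the map from the first cover to the second is bijective on geometric components. The main terms of the Lang--Weil estimate then cancel.

Realize the generic point of $R$ by $A$, $B$ and a tuple $t$ generating the two other copies, so that $t\perp_JAB$. Put
$$L=\acl(a,b),\qquad P=\acl(a)\acl(b),\qquad P^*=\acl(a,t)\acl(b,t).$$
The ring $E_0\otimes_{AB}k(R)$ is a field, because $R\to O$ has a geometrically irreducible generic fibre. So the function field of any geometric component of the second cover embeds in $P^*$ in a way that is the identity on $E_0$. It is therefore enough to show that $E\otimes_{E_0}P^*$ is a field.

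The extension $P/E_0$ is Galois and $E\cap P=E_0$, so $E\otimes_{E_0}P$ is the subfield $EP$ of $L$. The extension $L/P$ is Galois, and $L\cap P^*=P$ by Lemma~\ref{lem:spec}. Hence $L$ and $P^*$ are linearly disjoint over $P$, and $EP\otimes_PP^*$ is a field.
\end{proof}

\subsection{Construction of the algebraic group}

\setcounter{claim}{0}

Call $(y,F)$ \emph{admissible} if $y=(x^1,\ldots,x^s)$ consists of $s\ge1$ independent generic points of $W$, and $F(y)$ is a product with one factor $f(x^j)$ or $\overline{f(x^j)}$ for each $j$. A \emph{quadruple} consists of tuples $y_1,\ldots,y_4$ in a function field $E$ and functions $F_1,\ldots,F_4$ such that:
\begin{itemize}
\item $(y_1,F_1)$ is admissible;
\item any three of the $y_a$ are independent;
\item $\E_E\prod_aF_a(y_a)$ is large.
\end{itemize}
Its \emph{defect} is $\sum_a\dim y_a-\dim(y_1y_2y_3y_4)$. The defect equals $\iota(y_I;y_{I^c})$ for every nonempty proper subset $I\subset[1,4]$.

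\begin{claim}\label{cl:exist}
A quadruple exists.
\end{claim}

\begin{proof}
Consider tuples $y,a,b$ in a function field $E$ such that $(y,F)$ is admissible, $y\perp a$, $y\perp b$, and some average $\E_EF(y)F'(a)F''(b)$ is large. The hypothesis of complexity one gives an example, with $E=K(V)$, $y=x_i$, $a=x_I$ and $b=x_J$. Choose an example with $\iota(a;b)$ minimal, and copy it over $b$.

From $y'\perp b$ and $y'\perp_bya$ we get $y'\perp ya$. So $y,y',a$ are independent, and by symmetry so are $y,y',a'$. By Lemma~\ref{lem:copy}, the tuples $yy',a,a'$ form another example. By minimality, $(a,b)$ is modular. With $u=\acl(a)\cap\acl(b)$ we get
$$\dim(a'/yab)=\dim(a/b)=\dim(a'/u)\ge\dim(a'/a).$$
Hence $a'\perp_ay$, and so $y\perp aa'$. Symmetrically, $y'\perp aa'$.

Now copy over $aa'$, and let $y'',y'''$ be the copies of $y,y'$. Each of $y''$ and $y'''$ is independent of $aa'$, hence of $yy'$. In the same way, each of $y$ and $y'$ is independent of $y''y'''$. By Lemma~\ref{lem:copy}, these four tuples form a quadruple.
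\end{proof}

Let $r$ be the least defect of a quadruple.

\begin{claim}\label{cl:mod}
In a quadruple of defect $r$, the pair $(y_1y_b,\,y_cy_e)$ is modular whenever $\{b,c,e\}=\{2,3,4\}$. For each $a$ there is a tuple $u_a$ of dimension $r$, algebraic both over $y_a$ and over the other three tuples, such that $y_a$ is independent of the other three tuples over $u_a$.
\end{claim}

\begin{proof}
Copy over $y_cy_e$. Since any three of the $y_a$ are independent, so are any three of $y_1,y_b,y_1',y_b'$. These form a quadruple of defect $\iota(y_1y_b;y_1'y_b')\le r$. By minimality and Lemma~\ref{lem:copy}, the pair is modular.

Let $u_1$ generate the smallest field of definition, over $k$, of the locus of $y_1$ over $\acl(y_2y_3y_4)$. Put $u=\acl(y_1y_2)\cap\acl(y_3y_4)$. Modularity gives $y_1\perp_{uy_2}y_3y_4$, and so $u_1\in\acl(u,y_2)\subset\acl(y_1y_2)$. Likewise $u_1\in\acl(y_1y_3)$. As $y_2\perp_{y_1}y_3$, it follows that $u_1\in\acl(y_1)$. By construction $y_1\perp_{u_1}y_2y_3y_4$, and therefore $\dim u_1=\iota(y_1;y_2y_3y_4)=r$. The same argument applies to every index.
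\end{proof}

For $a=2,3,4$, choose among the coordinates of $y_a$ a transcendence basis $z_a$ of $y_a$ over $u_a$. Choose also a transcendence basis $z_5$ of $E$ over $K(y_1y_2y_3y_4)$. By Claim~\ref{cl:mod}, the tuple $z=z_2z_3z_4z_5$ is algebraically independent over $y_1u_2u_3u_4$. Over $z$, each $y_a$ with $a\ge2$ is interalgebraic with $u_a$. So Lemma~\ref{lem:slice} gives a quadruple of defect $r$ such that
\begin{equation}\label{eq:normal}
\dim y_2=\dim y_3=\dim y_4=r\quad\mbox{and}\quad E\mbox{ is finite over }K(y_1y_2y_3y_4).
\end{equation}
Among such quadruples, fix one for which the degree of this finite extension is least. Claim~\ref{cl:mod} applies to it, so $(y_1,y_2y_3y_4)$ and the three pairs $(y_1y_b,y_cy_e)$ are modular. Lemma~\ref{lem:reg} and the minimality of the degree give
\begin{equation}\label{eq:split}
E\subset\acl(y_1)\acl(y_2y_3y_4),\qquad E\subset\acl(y_1y_b)\acl(y_cy_e).
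\end{equation}

If $r=0$, then $y_2,y_3,y_4$ are constant, and Claim~\ref{cl:char} below holds with the trivial group. Until that claim is proved, we therefore assume that $r>0$.

We use the abelian group configuration theorem of Hrushovski, in the form given in~\cite[Theorem~F]{cps}. That result produces a type-definable group after an extension of the base. In an algebraically closed field such a group is algebraic, and the extra parameters can be specialized to $k$.

\begin{theorem}\label{th:config}
Let $a_1,\ldots,a_4$ be tuples such that any three are independent over $k$ and each is algebraic over the other three. Suppose that $(a_I,a_{I^c})$ is modular whenever $|I|=2$. Then there are a connected commutative algebraic group $G$ over $k$ and points $g_j\in G(\Omega)$ with $\acl(g_j)=\acl(a_j)$ and $g_1+g_2+g_3+g_4=0$, any three of which are independent generic points of $G$.
\end{theorem}

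The theorem applies to $u_1,y_2,y_3,y_4$. Indeed, each of these has dimension $r$, any three are independent, and together they have dimension $3r$. Moreover $y_1\perp_{u_1y_b}y_cy_e$, so the field $\acl(y_1y_b)\cap\acl(y_cy_e)$, of transcendence degree $r$, lies in $\acl(u_1y_b)$.

Thus $g=(g_1,\ldots,g_4)$ is a generic point of
$$S=\Big\{(s_1,\ldots,s_4)\in G^4:\sum s_a=0\Big\}\cong G^3 .$$
Put $L_a=\acl(g_a)$, $L_{ab}=\acl(g_a,g_b)$ and $L=\acl(g)$. The following lemma is proved in Section~\ref{sec:galois}.

\begin{lemma}\label{lem:galois}
$L_{12}L_{34}\cap L_{13}L_{24}\cap L_{14}L_{23}=L_1L_2L_3L_4$.
\end{lemma}

\begin{claim}\label{cl:sep}
$E\subset\acl(y_1)\acl(y_2)\acl(y_3)\acl(y_4)$.
\end{claim}

\begin{proof}
Put $P=\acl(y_1)$. The fields $P$ and $L$ are independent over the algebraically closed field $L_1$, so they are linearly disjoint over it. Hence restriction identifies $\Gal(PL/Pk(g))$ with $\Gal(L/L_1k(g))$. By~(\ref{eq:split}) the field $EPk(g)$ lies in $PL$. It therefore equals $PN$, where $N=L\cap EPk(g)$.

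Again by~(\ref{eq:split}), $N\subset L\cap L_{ce}\acl(L_{1b},y_1)$. Lemma~\ref{lem:spec}, with $J=L_1$ and $t=y_1$, gives $N\subset L_{1b}L_{ce}$. This holds for $b=2,3,4$, so $N\subset L_1L_2L_3L_4$ by Lemma~\ref{lem:galois}.
\end{proof}

\subsection{Construction of the trace function}\label{sec:char}

We first fix some terminology, which is also used in Section~\ref{sec:galois}. A \emph{coordinate divisor of type $a$} is a divisor $\{s\in S:s_a\in\Delta\}\cong\Delta\times G^2$, where $\Delta$ is a prime divisor of $G$. To \emph{divide by $n$} is to replace $g$ by a point $g'\in S(\Omega)$ with $ng'=g$. This changes none of the fields $L_a$, $L_{ab}$ and $L$.

We have $k\cong\mathbb C$, and $G(\mathbb C)$ is topologically a product of circles and a Euclidean space. Together with the purity of the branch locus, this gives two standard facts.

\begin{itemize}
\item[(G1)] A finite extension of $k(g)$ which is unramified at all prime divisors of $S$ lies in $k(g')$ after a suitable division. The same holds for $k(g_a)$, $G$ and $k(g'_a)$.
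\item[(G2)] Pullback under multiplication by $n$ annihilates $H^2(G,\mu_n)$.
\end{itemize}

By (G1), the Galois group of a finite Galois extension of $k(g)$ or $k(g_a)$ is, after a suitable division, generated by its inertia groups at prime divisors. Further divisions then do not change it.

\begin{claim}\label{cl:char}
There are a geometrically irreducible variety $Z$ over $K$, a dominant generically finite map $y_1\colon Z\to W^s$, a morphism $\phi$ from $Z$ to a connected commutative algebraic group $G'$ over $K$, and an ultraproduct $\chi$ of characters of the groups $G'(\F_q)$, such that
$$q^{-\dim Z}\sum_{z\in Z(K)}F_1(y_1(z))\,\chi(\phi(z))$$
is large.
\end{claim}

\begin{proof}
By Claim~\ref{cl:sep} there are finite Galois extensions $E_a$ of $K(y_a)$ whose compositum $\tilde E$ contains $E$. They need not be regular over $K$. The group $H=\Gal(\tilde E/E)$ embeds in $\prod_a\Gal(E_a/K(y_a))$. Choose integral $K$-schemes $Y_a$ with function fields $E_a$, each Galois and \'etale over a model of $K(y_a)$. Choose also a model $\tilde X\subset\prod_aY_a$ of $\tilde E$ which is an $H$-torsor over a model $X$ of $E$. A point $(\tilde y_a)\in\tilde X(k)$ lies over a $K$-point of $X$ if and only if
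\begin{equation}\label{eq:frob}
\sigma\tilde y_a=h_a\tilde y_a\qquad(a=1,\ldots,4)
\end{equation}
for some $h=(h_a)\in H$, and this $h$ is unique.

Choose a finite extension $R_a$ of $kE_a(g_a)$ such that the algebraic closure $R_a^0$ of $k(g_a)$ in $R_a$ is Galois over $k(g_a)$. After a division, we may assume that $\Gamma_a=\Gal(R_a^0/k(g_a))$ is generated by inertia groups. In the Galois group of $R_1^0\cdots R_4^0$ over $k(g)$, the inertia groups at coordinate divisors of type $a$ generate $\Gamma_a$ and act trivially on the other three fields. So this Galois group is $\prod_a\Gamma_a$.

Take affine models $T_a$ of $R_a$ over $k$, with smooth maps $\phi_a\colon T_a\to G$ given by $g_a$ and quasi-finite maps $T_a\to Y_a\otimes k$. Put
$$T=\Big\{(t_1,\ldots,t_4)\in\prod_aT_a:\sum_a\phi_a(t_a)=0\Big\}.$$
The variety $T$ is smooth over $S$. Its generic fibre is irreducible, by the previous paragraph and because $R_a/R_a^0$ is regular. Hence $T$ is irreducible, of dimension $\dim y_1+2r=\dim X$, with function field $R_1\cdots R_4$. It maps rationally to $\tilde X\otimes k$, and its induced map to $X\otimes k$ has some finite degree $\lambda$.

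Let $Z_a(h_a)$ be the set of $t_a\in T_a(k)$ whose image $\tilde y_a\in Y_a(k)$ satisfies~(\ref{eq:frob}). These points lie over $K$-rational values of $y_a$, with a bounded number over each value. So $|Z_a(h_a)|=O(q^{\dim y_a})$, and all these points are defined over one field $K_j$. We may assume that $G$, the $T_a$ and all the maps are also defined over $K_j$. Then
$$\lambda\sum_{v\in X(K)}\prod_aF_a(y_a)=\sum_{h\in H}\ \sum_{t\in T\cap\prod_aZ_a(h_a)}\prod_aF_a(y_a)+O(q^{\dim X-1}).$$
The error accounts for points in proper closed subsets of $X$ and $T$. Their images $(y_1,\ldots,y_4)$ are $K$-points of a variety of smaller dimension, and each image has a bounded number of preimages.

Fix $h$ for which the inner sum, divided by $q^{\dim X}$, is large. Define $\Psi_a$ on the group $G(K_j)$ by letting $\Psi_a(u)$ be the sum of $F_a(y_a)$ over the $t_a\in Z_a(h_a)$ with $\phi_a(t_a)=u$. The inner sum is $(\Psi_1*\Psi_2*\Psi_3*\Psi_4)(0)$. For $a\ge2$, the function $\Psi_a$ is bounded and is supported on $O(q^r)$ points. Fourier inversion and Parseval's identity bound the inner sum by
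$$\max_\chi|\hat\Psi_1(\chi)|\cdot\|\Psi_2\|_{\ell^1}\|\Psi_3\|_{\ell^2}\|\Psi_4\|_{\ell^2}=O(q^{2r})\max_\chi|\hat\Psi_1(\chi)|,$$
where $\hat\Psi_1(\chi)=\sum_u\Psi_1(u)\chi(u)$. So $q^{-\dim y_1}\hat\Psi_1(\chi)$ is large for some character $\chi$.

Finally, write all coordinates in a basis of $K_j$ over $K$. As $\sigma$ is $K$-linear, $Z_1(h_1)$ is the set of $K$-points of a variety over $K$. The map $\phi_1$ becomes a morphism to the Weil restriction $G'$ of $G$, and $G'(K)=G(K_j)$. The components of the Zariski closure of $Z_1(h_1)$ in this variety are geometrically irreducible. Since $y_1$ has bounded fibres on $Z_1(h_1)$, they have dimension at most $\dim y_1$, and those of this dimension map dominantly to $W^s$. One of the latter carries a large sum. Take it as $Z$.
\end{proof}

Apply Lemma~\ref{lem:slice} with a transcendence basis of $x^2,\ldots,x^s$. This reduces Claim~\ref{cl:char} to the case $s=1$. Conjugating if necessary, we may assume that $F_1=f$. Shrink $Z$ so that $\pi=y_1$ is finite \'etale onto a smooth principal open set $U\subset W$.

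In almost all factors of the ultraproduct, Lang's isogeny gives a rank one sheaf $\cL_\chi$ on $G'$, of finite order, whose trace function is $\chi$. The sheaf $\pi_*\phi^*\cL_\chi$ corresponds to a representation of $\pi_1(U)$ with finite image and bounded dimension. Its trace function
$$t(x)=\sum_{z\in Z(K),\ \pi(z)=x}\chi(\phi(z))$$
has large correlation with $\bar f$. By (C2), the next claim shows that $\bar t$ is a $C$-trace function for some fixed $C$. Hence $\|f\|_C$ is large, which is the contradiction we needed.

\begin{claim}
After shrinking $U$ and $Z$, the complexity of $\phi^*\cL_\chi$ is bounded independently of $q$ and $\chi$.
\end{claim}

\begin{proof}
Choose smooth affine curves over $K$ through the identity of $G'$ whose tangent lines there span the Lie algebra. By Rosenlicht's theorem~\cite[Chapters~III and~V]{serre}, the inclusion of each curve in $G'$ factors through a homomorphism from its generalized Jacobian, for some modulus $\mathfrak m$ supported at infinity. This factorization spreads out to almost all factors. By class field theory~\cite[Chapter~VI]{serre}, the restriction of $\cL_\chi$ to the curve has conductor dividing $\mathfrak m$. So this restriction has bounded complexity, by (C3).

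The sum map from the product of the curves to $G'$ is dominant. Therefore every geometric point of $G'$ is a sum of $2\dim G'$ points on the curves. After shrinking, there is thus a finite \'etale cover $Z'\to Z$ on which $\phi$ is a sum of morphisms $c_j$ to these curves. As $\cL_\chi$ is multiplicative, the pullback of $\phi^*\cL_\chi$ to $Z'$ is $\bigotimes_jc_j^*\cL_\chi$, which has bounded complexity. The sheaf $\phi^*\cL_\chi$ is a direct summand of the direct image of this pullback. Now apply (C1) and (C2).
\end{proof}

This completes the proof of Theorem~\ref{th:inverse}, given Lemma~\ref{lem:galois}.

\section{Proof of Lemma~\ref{lem:galois}}\label{sec:galois}

\setcounter{claim}{0}

Put $L_0=L_1L_2L_3L_4$. The intersection in the lemma contains $L_0$ and is Galois over $k(g)$. Let $N$ be a finite Galois extension of $k(g)$ contained in the intersection, with group $Q$. We must show that $N\subset L_0$. We are free to divide, replacing $N$ by $Nk(g')$, because $k(g')\subset L_0$. So we may assume that $Q$ is generated by its inertia groups at the prime divisors of $S$.

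We use the following observation repeatedly. If a prime divisor of $S$ dominates $G^I$ under the projection to the coordinates in $I$, where $|I|\le 2$, then its valuation is trivial on $k(g_I)$. Hence its inertia groups in $\Gal(L/k(g))$ fix $L_I$ pointwise.

\begin{claim}\label{cl:ram}
The extension $N$ is ramified only at coordinate divisors.
\end{claim}

\begin{proof}
Suppose that $N$ is ramified at a prime divisor $Y$. Consider a partition of $[1,4]$ into pairs $I$ and $I^c$. Since $N\subset L_IL_{I^c}$, the divisor $Y$ cannot dominate both $G^I$ and $G^{I^c}$. So it is the preimage of a divisor under one of the two projections. It is then invariant under the subgroup of $S$ consisting of the elements supported on the other pair.

We obtain three pairs, one from each partition. If they had a common element, their subgroups would generate $S$, which is impossible. So they form a triangle which misses some index $a$. Their subgroups generate $\{s\in S:s_a=0\}$, and $Y$ is a coordinate divisor of type $a$.
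\end{proof}

Let $Q_a$ be the subgroup of $Q$ generated by the inertia groups at coordinate divisors of type $a$. It is normal, and $Q=Q_1Q_2Q_3Q_4$.

\begin{claim}\label{cl:comm}
The groups $Q_a$ and $Q_b$ commute for $a\ne b$.
\end{claim}

\begin{proof}
Take $a=1$ and $b=2$. An inertia element of type $1$ fixes $L_{24}$ pointwise, and one of type $2$ fixes $L_{13}$ pointwise. Both elements preserve both fields. Their commutator therefore fixes $L_{13}L_{24}$, which contains $N$.
\end{proof}

Let $\rho$ be an irreducible complex representation of $Q$. It suffices to show that $\rho$ is trivial on $\Gal(L/L_0)$. By Claim~\ref{cl:comm}, $\rho=\rho_1\otimes\cdots\otimes\rho_4$, where $\rho_a$ is an irreducible representation of $Q_a$. The projectivization $\bar\rho_a$ of $\rho_a$ extends to a projective representation of $Q$ which is trivial on $Q_b$ for $b\ne a$.

By Claim~\ref{cl:ram} and purity, $\bar\rho_a$ is unramified on $\{s\in S:s_a\in U\}\cong U\times G^2$ for some dense open set $U\subset G$. Dividing by the exponent of $Q$ makes it trivial on $\pi_1(G^2)$. It then comes from a projective representation of $\Gal(L_a/k(g_a))$.

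\begin{claim}\label{cl:lift}
After a division, each $\bar\rho_a$ lifts to a linear representation $\tilde\rho_a$ of $\Gal(L_a/k(g_a))$ with finite image.
\end{claim}

\begin{proof}
The obstruction to lifting is a class $\alpha_a\in H^2(k(g_a),\mathbb Q/\mathbb Z)\cong\Br k(g_a)$. Since $\rho$ lifts $\bigotimes_a\bar\rho_a$, we have $\sum_a\alpha_a=0$ in $\Br k(g)$.

Take residues at a coordinate divisor $\Delta\times G^2$ of type $a$. The classes $\alpha_b$ with $b\ne a$ are unramified there. The residue of $\alpha_a$ is the image of its residue at $\Delta$ under the map
$$H^1(k(\Delta),\mathbb Q/\mathbb Z)\to H^1(k(\Delta\times G^2),\mathbb Q/\mathbb Z).$$
This map is injective, because $k(\Delta)$ is algebraically closed in $k(\Delta\times G^2)$. Thus $\alpha_a$ has zero residue at every prime divisor of $G$. By purity for the Brauer group~\cite[Chapter~3]{cts}, it lies in $\Br G$. By the Kummer sequence it comes from $H^2(G,\mu_n)$ for some $n$, and by (G2) dividing by $n$ annihilates it.
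\end{proof}

We now have $\rho\cong\zeta\otimes\tilde\rho_1\otimes\cdots\otimes\tilde\rho_4$, where $\zeta$ is a character of $\Gal(L/k(g))$ of some finite order $n$. Each $\tilde\rho_a$ is trivial on $\Gal(L/L_0)$, so it remains to treat $\zeta$.

By Kummer theory, $\zeta$ corresponds to the $n$-th root of a function $P\in k(g)$. Both $\rho$ and the $\tilde\rho_a$ are ramified only at coordinate divisors, and so is $\zeta$. Hence the divisor of $P$ is congruent modulo $n$ to a sum of pullbacks of divisors $\Delta_a$ of $G$ under the four projections.

The group $\mathrm{Pic}(G)/n$ embeds in $H^2(G,\mu_n)$. By (G2), after dividing by $n$, each $\Delta_a$ is congruent modulo $n$ to the divisor of a function $P_a\in k(g_a)$. An $n$-th root of $P/(P_1P_2P_3P_4)$ then generates an extension which is unramified at every prime divisor of $S$. By (G1) this root lies in $L_0$. The $n$-th roots of the $P_a$ also lie in $L_0$, and hence so do those of $P$. Thus $\zeta$ is trivial on $\Gal(L/L_0)$, which proves Lemma~\ref{lem:galois}.

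\begin{thebibliography}{99}

\bibitem{bb} M.~Bays, E.~Breuillard. Projective geometries arising from Elekes--Szab\'o problems. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 627--681.

\bibitem{bc} J.~Bourgain, M.-C.~Chang. Nonlinear Roth type theorems in finite fields. {\em Israel J. Math.} 221 (2017), 853--867.

\bibitem{cps} A.~Chernikov, Y.~Peterzil, S.~Starchenko. Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs. {\em Duke Math. J.} 173 (2024); arXiv:2104.02235.

\bibitem{clm} S.~Chow, Z.~L.~Lim, A.~Mudgal. Generalised Fermat equations in dense variables over finite fields and rings. arXiv:2601.00135.

\bibitem{cts} J.-L.~Colliot-Th\'el\`ene, A.~N.~Skorobogatov. {\em The Brauer--Grothendieck Group.} Springer, 2021.

\bibitem{deligne} P.~Deligne. La conjecture de Weil II. {\em Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{dls} D.~Dong, X.~Li, W.~Sawin. Improved estimates for polynomial Roth type theorems in finite fields. {\em J. Anal. Math.} 141 (2020), 689--705.

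\bibitem{es} G.~Elekes, E.~Szab\'o. How to find groups? (And how to use them in Erd\H os geometry?) {\em Combinatorica} 32 (2012), 537--571.

\bibitem{fk} A.~Frieze, R.~Kannan. Quick approximation to matrices and applications. {\em Combinatorica} 19 (1999), 175--220.

\bibitem{gowers} W.~T.~Gowers. Hypergraph regularity and the multidimensional Szemer\'edi theorem. {\em Ann. of Math.} 166 (2007), 897--946.

\bibitem{green} B.~Green. A Szemer\'edi-type regularity lemma in abelian groups, with applications. {\em Geom. Funct. Anal.} 15 (2005), 340--376.

\bibitem{gt} B.~Green, T.~Tao. Linear equations in primes. {\em Ann. of Math.} 171 (2010), 1753--1850.

\bibitem{gs} K.~Gyarmati, A.~S\'ark\"ozy. Equations in finite fields with restricted solution sets II (algebraic equations). {\em Acta Math. Hungar.} 119 (2008), 259--280.

\bibitem{hl} G.-D.~Hong, Z.~L.~Lim. Three term rational function progressions in finite fields. arXiv preprint, 2024.

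\bibitem{hrushovski} E.~Hrushovski. Groupoids, imaginaries and internal covers. {\em Turkish J. Math.} 36 (2012), 173--198.

\bibitem{ksv09} D.~Kr\'al', O.~Serra, L.~Vena. A combinatorial proof of the removal lemma for groups. {\em J. Combin. Theory Ser. A} 116 (2009), 971--978.

\bibitem{ksv12} D.~Kr\'al', O.~Serra, L.~Vena. A removal lemma for systems of linear equations over finite fields. {\em Israel J. Math.} 187 (2012), 193--207.

\bibitem{ksv13} D.~Kr\'al', O.~Serra, L.~Vena. On the removal lemma for linear systems over abelian groups. {\em European J. Combin.} 34 (2013), 248--259.

\bibitem{lw} S.~Lang, A.~Weil. Number of points of varieties in finite fields. {\em Amer. J. Math.} 76 (1954), 819--827.

\bibitem{nrs} B.~Nagle, V.~R\"odl, M.~Schacht. The counting lemma for regular $k$-uniform hypergraphs. {\em Random Structures Algorithms} 28 (2006), 113--179.

\bibitem{peluse} S.~Peluse. Three-term polynomial progressions in subsets of finite fields. {\em Israel J. Math.} 228 (2018), 379--405.

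\bibitem{rs} V.~R\"odl, J.~Skokan. Regularity lemma for $k$-uniform hypergraphs. {\em Random Structures Algorithms} 25 (2004), 1--42.

\bibitem{sawin} W.~Sawin, with A.~Forey, J.~Fres\'an and E.~Kowalski. Quantitative sheaf theory. {\em J. Amer. Math. Soc.} 36 (2023), 653--726.

\bibitem{serre} J.-P.~Serre. {\em Algebraic Groups and Class Fields.} Springer, 1988.

\bibitem{shapira} A.~Shapira. A proof of Green's conjecture regarding the removal properties of sets of linear equations. {\em J. London Math. Soc.} 81 (2010), 355--373.

\bibitem{szegedy} B.~Szegedy. The symmetry preserving removal lemma. {\em Proc. Amer. Math. Soc.} 138 (2010), 405--408.

\bibitem{tao06} T.~Tao. A variant of the hypergraph removal lemma. {\em J. Combin. Theory Ser. A} 113 (2006), 1257--1280.

\bibitem{tao15} T.~Tao. Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets. {\em Contrib. Discrete Math.} 10 (2015), 22--98.

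\bibitem{vena} L.~Vena. On the removal lemma for linear configurations in finite abelian groups. arXiv:1505.02280.

\end{thebibliography}
\end{document}
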